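# An Arnold–Liouville Theorem for Ultradiscrete Integrable Systems: Algebraic Linearization, Degree Growth and Tropical Tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that straight motion on tropical tori, found model by model in soliton cellular automata, follows from integrability alone. Every Liouville integrable birational map has an iterate that is a translation on a family of torsors under commutative algebraic groups. As a consequence its degree growth is bounded, linear or quadratic in every dimension, and its algebraic entropy vanishes. If the map is subtraction-free and its ultradiscretization is reversible, then finitely many piecewise linear conserved quantities cut the phase space into level sets of the form $(\mathbb R^r/\Lambda)/\mathfrak W$, with $\mathfrak W$ finite. On each of them an iterate of the time evolution is a translation, and the integer states form $(\mathbb Z^r/\Lambda)/\mathfrak W$. This holds for all level sets, including the singular ones. No Lax pair, spectral curve or Bethe ansatz is assumed.

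## 1 Introduction

### 1.1 Background

Many soliton cellular automata come from birational maps by ultradiscretization, which replaces $(+,\times,/)$ by $(\min,+,-)$ [TTMS]. For the periodic box-ball system, the initial value problem was solved in [KTT] by turning the dynamics into a straight motion on a finite torus. Kuniba and Takagi [KT] proposed the same scheme for the periodic automaton of type $A^{(1)}_n$. Their conjecture identifies a level set with

$$
\bigl(\mathbb Z^G/B\mathbb Z^G\bigr)\Big/\prod_{a,i}\mathfrak S_{m^{(a)}_i}. \tag{1.1}
$$

Here $B$ is a period matrix built from Bethe ansatz data, and the symmetric groups permute strings of equal color and length [KT, Conjecture 3.2 and Remark 4.1]. They expected the picture to be universal, and they left its geometric meaning open.

Similar tori appear in other models, each time through a tool special to the model. What is missing is the analogue of the Arnold–Liouville theorem, which would derive the tori from integrability itself. The discrete form of that theorem [V1] does not survive ultradiscretization. Independent integrals may become dependent in the limit, and integer states often lie on singular level sets.

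An older question concerns the birational maps themselves. Since [V2, BV], slow growth of the degrees of the iterates has been the standard test of integrability. The test rests on the expectation that a Liouville integrable map has zero algebraic entropy, and in fact at most quadratic degree growth.

We settle both questions. The following table shows which general object plays the role of each ingredient of (1.1).

| Periodic automaton [KT] | General integrable map |
|---|---|
| soliton content | a valuation on the field of integrals |
| $\mathbb Z^G/B\mathbb Z^G$ | integer points of the skeleton of a semiabelian variety |
| permutations of equal strings | a Galois group acting on the skeleton |
| velocity vector | tropicalization of a point of the semiabelian variety |

### 1.2 A quick exposition

Let $f$ be a birational map that preserves a rational Poisson bracket and has a complete set of rational first integrals in involution. Our results are as follows.

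- An iterate of $f$ is a translation on torsors under connected commutative algebraic groups (Theorem 3.2).
- The sequence $\deg f^n$ has order of magnitude $1$, $n$ or $n^2$ (Theorem 3.4).
- If $f$ is subtraction-free and its ultradiscretization $T$ is one to one, then an iterate of $T$ is linearized on every level set, and the integer states have the shape (1.1) (Theorem 4.1).

Two small examples show what the last statement has to accommodate.

**Example 1.1.** The Lyness map $(x,y)\mapsto(y,(y+\alpha)/x)$ preserves $\alpha$ and $I=(1+x)(1+y)(\alpha+x+y)/xy$. Let $X,Y,c$ be the tropical counterparts of $x,y,\alpha$, with $c<0$. Then
$$T(X,Y)=(Y,\min(Y,c)-X).$$
The tropicalization of $I$ is constant on the whole square $[c,0]^2$, so it gives no information there. The integral $I-\alpha-2$ does better. On the square it tropicalizes to
$$\tfrac c2-\max\bigl(|X-\tfrac c2|,\,|Y-\tfrac c2|\bigr).$$
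The level set of radius $\rho$ is a circle of lattice length $8\rho$, and $T$ shifts it by $2\rho$. So the conserved quantities have to be chosen from the whole field of integrals.

**Example 1.2.** The map $(x,y)\mapsto(y,(1+y^2)/x)$ preserves $(1+x^2+y^2)/xy$. The tropical level sets are $\max(X+Y,|X-Y|)=c$, with $c\ge0$. For $c>0$ this is a broken line, which $T$ shifts by $c$. For $c=0$ it is the half-line $\mathbb R/\{\pm1\}$. So finite quotients cannot be avoided.

### 1.3 Related works

1. Beyond the box-ball system, tropical linearizations are known for QRT maps [N] and for generic level sets of the periodic Toda lattice [IT]; see also [II]. For dimer models, George [Ge] recently tropicalized Fock's inverse spectral transform, allowing non-smooth tropical curves, and announced joint work with Galashin on the forward transform. All these works start from an explicit curve.

2. The quadratic bound on degrees is known for integrable maps of surfaces (see [DF]) and for maps with invariant curves [Be]. We know of no earlier proof for general Liouville integrable maps. Invariants alone do not suffice: [GJTV] gives four-dimensional maps with two invariants and cubic or exponential growth. Theorem 3.4 shows that such maps are not Liouville integrable for any rational bracket.

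3. We borrow several tools. Closed one-forms are represented on algebraic groups as in [FW], and the height estimate refines one of Serre [S]. Describing tropical points through a volume form goes back to [KS, GHK], and the weight function we use is that of [JM, Te]. For abelian varieties over discretely valued fields, Lemma 4.3 is due to Halle and Nicaise [HN]. Skeleta were used to study piecewise linear dynamics in [Fi].

4. The hypotheses of Theorem 4.1 hold, after passing to an iterate, for the discrete dynamics of cluster integrable systems [GK, GR], to which periodic box-ball systems are related by [ILP]. They also hold for the simply laced $Q$-systems [W]. The theorem does not compute $\Lambda$ and $\mathfrak W$ for a given model. In particular we make no claim about the description by rigged configurations conjectured in [KT].

### 1.4 Contents of paper

Section 2 defines integrability and the tropical dynamics, and introduces the weight of a volume form. Section 3 linearizes the birational map and determines its degree growth. Section 4 constructs action-angle variables for the ultradiscrete system. Three auxiliary proofs are given in Appendices A–C.

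## 2 Integrable maps and their ultradiscretization

### 2.1 Integrable maps

Let $f$ be a birational self-map of an irreducible complex variety of dimension $N$, with function field $F$. We use the broad notion of integrability of [Bo].

**Definition 2.1.** The map $f$ is *integrable* if, for some $k_0$, there are

- algebraically independent $I_1,\dots,I_{k_0}\in F$ fixed by $f^*$, and
- derivations $V_1,\dots,V_{N-k_0}$ of $F/\mathbb C$, linearly independent over $F$, which kill the $I_j$ and commute with each other and with $f^*$.

We call $f$ *Liouville integrable* if it preserves a rational Poisson bracket of rank $2n$ and fixes $N-n$ algebraically independent rational functions $I_j$ in involution. The kernel of the bracket has dimension $N-2n$, so $n$ of the derivations $\{I_j,\cdot\}$ are linearly independent. Hence a Liouville integrable map is integrable.

Let $\mathcal K\subset F$ be the field of functions fixed by some iterate of $f$. We call its elements *integrals*. As $\mathcal K$ is finitely generated, it is fixed by a single iterate
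$$g=f^s.$$
An element of $F$ algebraic over $\mathcal K$ has a finite orbit, so $\mathcal K$ is algebraically closed in $F$. Thus $\bar F=F\otimes_{\mathcal K}\bar{\mathcal K}$ is a field. We put
$$k=\operatorname{trdeg}_{\mathbb C}\mathcal K,\qquad d=N-k.$$

### 2.2 Weight of a volume form

All valuations are real valued and trivial on $\mathbb C$. A valued field $(F,u)$ has the graded ring
$$\operatorname{gr}F=\bigoplus_\lambda\{u\ge\lambda\}/\{u>\lambda\}.$$
This is a domain and is unchanged by completion. An algebraic extension of valued fields induces an algebraic extension of graded rings.

Let $K\subset F$ be a subfield. Elements $y_1,\dots,y_m\in F^*$ are *independent over $K$ at $u$* if their initial forms are algebraically independent over $\operatorname{gr}K$. Equivalently,
$$u\Bigl(\sum a_ny^n\Bigr)=\min_n u(a_ny^n)$$
for all Laurent polynomials over $K$.

Suppose $F/K$ is finitely generated of transcendence degree $m$. We call $u$ *Abhyankar over $K$* if an independent $m$-tuple $y$ exists. Write $\mathrm d\log y=\bigwedge_i \mathrm dy_i/y_i$. The *weight* of a top form $\eta\in\Omega^m_{F/K}$ is
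$$\operatorname{wt}_u(\eta)=u(\eta/\mathrm d\log y).$$

Say that a derivation $D$ is *bounded* if $u(D\varphi)\ge u(\varphi)$ for all $\varphi$.

**Lemma 2.2.**

(i) A bounded derivation extends to a bounded derivation of the completion and of any algebraic valued extension. In particular, $D_i=y_i\,\partial/\partial y_i$ is bounded on the completion $\hat F$.

(ii) For $z_1,\dots,z_m\in\hat F^*$ one has $u\bigl(\det(D_iz_j/z_j)\bigr)\ge0$, with equality if and only if $z$ is independent over $K$.

The proof is in Appendix A. By (ii), the weight does not depend on $y$.

Transcendence degrees add in towers, and that of a graded ring is at most that of the field. Hence $u$ is Abhyankar over $\mathbb C$ if and only if $v=u|_{\mathcal K}$ is Abhyankar over $\mathbb C$ and $u$ is Abhyankar over $\mathcal K$. In that case, for top forms $\beta$ of $\mathcal K/\mathbb C$ and $\eta$ of $F/\mathcal K$,
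$$\operatorname{wt}_u(\beta\wedge\eta)=\operatorname{wt}_v(\beta)+\operatorname{wt}_u(\eta). \tag{2.1}$$

### 2.3 Tropical dynamics

Let $F=\mathbb C(x_1,\dots,x_N)$ and $\omega=\mathrm d\log x$. A *state* $w\in\mathbb R^N$ defines the monomial valuation
$$v_w\Bigl(\sum c_nx^n\Bigr)=\min_{c_n\ne0}\langle n,w\rangle .$$
For $\varphi\in F^*$, the function $\varphi^{\rm trop}(w)=v_w(\varphi)$ is continuous and piecewise linear. If $\varphi$ is subtraction-free, this is its usual ultradiscretization. Lemma 2.2 gives, for every $u$ that is Abhyankar over $\mathbb C$,
$$\operatorname{wt}_u(\omega)\ge0,\quad\text{with equality if and only if }u=v_w\text{ for some }w. \tag{2.2}$$

If all $f^*x_i$ are subtraction-free, the ultradiscretization of $f$ is
$$T(w)=\bigl(v_w(f^*x_i)\bigr)_i .$$
We call $T$ *reversible* if it is injective. This holds, for instance, when $f^{-1}$ is also subtraction-free. Parameters can be included as coordinates fixed by $f$.

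**Proposition 2.3.** If $T$ is reversible, then $T$ is bijective, $v_w\circ f^*=v_{T(w)}$ for all $w$, and $f^*\omega=\pm\omega$.

*Proof.* The map $T$ is continuous, positively homogeneous and injective. It is therefore proper, and it is open by invariance of domain. So it is bijective.

Its linear pieces are nonsingular integer matrices. If the coordinates of $w$ are linearly independent over $\mathbb Q$, so are those of $T(w)$. The only valuation with these values on the $x_i$ is $v_{T(w)}$, so $v_w\circ f^*=v_{T(w)}$. By continuity this holds for all $w$.

Put $J=f^*\omega/\omega$, and let $u$ be the order of vanishing along a prime divisor of $(\mathbb P^1)^N$. Then
$$u(J)+\operatorname{wt}_u(\omega)=\operatorname{wt}_u(f^*\omega)\ge0 .$$
Equality forces $u\circ f^*$ to be monomial, and hence $u$ to be monomial, because $T$ is surjective. For a boundary divisor, $\operatorname{wt}_u(\omega)=0$, so $u(J)\geq 0$. For any other divisor, $\operatorname{wt}_u(\omega)=1$ and the inequality is strict, so again $u(J)\ge0$. Thus $J$ has no poles and is constant.

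Finally take $w$ with $\mathbb Q$-independent coordinates. Then $J$ is the determinant of the exponent matrix of the leading monomials of the $f^*x_i$. This matrix is unimodular, since $v_w$ and $v_{T(w)}$ have the same value group. ∎

## 3 Linearization of birational dynamics

### 3.1 Translation on a torsor

We need the following known fact [FW]. A short proof is included in Appendix B.

**Lemma 3.1.** Every closed rational one-form on a complex variety is the pullback of an invariant one-form by a rational map to a connected commutative algebraic group.

**Theorem 3.2.** Let $f$ be integrable. There exist a connected commutative algebraic group $A$ over $\mathcal K$, an $A$-torsor $Y$ with function field $F$, and a point $a\in A(\mathcal K)$ with Zariski dense multiples, such that $g=f^s$ acts on $Y$ as translation by $a$. Any birational map that fixes $\mathcal K$ and commutes with $g$ is a translation by a point of $A(\mathcal K)$.

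*Proof.* **Step 1: invariant closed forms.** Let $\mathcal K_0=\mathbb C(I_1,\dots,I_{k_0})$. The $V_i$ form a basis of the derivations of $F/\mathcal K_0$. The dual basis of $\Omega^1_{F/\mathcal K_0}$ is invariant under $f$, and it is closed because the $V_i$ commute. Its image in $\Omega^1_{\bar F/\bar{\mathcal K}}$ consists of closed, $g$-invariant forms $\theta_i$ that span this space over $\bar F$.

In Steps 2 and 3 we work over $\bar{\mathcal K}$, which is abstractly isomorphic to $\mathbb C$. Let $U$ be a variety with function field $\bar F$. Expanding in a $\mathcal K$-basis of $\bar{\mathcal K}$ shows that a function on $U$ fixed by an iterate of $g$ is constant.

**Step 2: an equivariant map to a group.** Apply Lemma 3.1 to each $\theta_i$ and take the product. We obtain $\phi:U\dashrightarrow A'$ and invariant forms $\eta_i$ with $\phi^*\eta_i=\theta_i$.

Among the connected algebraic subgroups of $A'$ on which all $\eta_i$ vanish, there is a largest one. The $\eta_i$ descend to the quotient by it. So we may assume that this subgroup is trivial.

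Put $\psi=\phi\circ g-\phi$. Invariant forms on a commutative group are additive, so
$$\psi^*\eta_i=g^*\theta_i-\theta_i=0 .$$
For large $m$, the map
$$(y_1,y_1',\dots,y_m,y_m')\longmapsto\sum_j\bigl(\psi(y_j)-\psi(y_j')\bigr)$$
is dominant onto a connected algebraic subgroup. It pulls each $\eta_i$ back to zero. In characteristic zero the $\eta_i$ therefore vanish on this subgroup, which is then trivial. Hence $\psi$ is a constant $a'$, that is,
$$\phi\circ g=\phi+a' .$$

Let $A''$ be the identity component of the closure of $\mathbb Za'$. The composite $U\dashrightarrow A'/A''$ is invariant under an iterate of $g$, so it is constant. After a translation, $\phi$ maps into $A''$, and then $a'\in A''$. The closure of the image of $\phi$ is stable under translation by $a'$, so it equals $A''$. Since the $\theta_i$ span the cotangent space, $\phi$ is generically finite.

**Step 3: the cover is unramified.** Let $\bar Y\to A''$ be the normalization of $A''$ in $\bar F$. It is finite, and $g$ acts on $\bar Y$ as an automorphism. The image of the non-étale locus is a proper closed subset stable under translation by $a'$, so it is empty.

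The fundamental group of $A''$ is a finitely generated abelian group. A connected finite étale cover is therefore a quotient of some multiplication map $[m]:A''\to A''$ by a finite subgroup. So $\bar Y$ is a connected commutative algebraic group and $\phi$ is an isogeny.

The morphism $y\mapsto g(y)-y$ takes values in the finite set $\phi^{-1}(a')$, so it is a constant $a$. The multiples of $a$ are dense, since their images are.

**Step 4: descent.** Consider a birational self-map of $\bar Y$, linear or semilinear over $\bar{\mathcal K}$, that commutes with $g$. Its indeterminacy locus is stable under translation by $a$, hence empty. So the map is an automorphism. If it is linear, it commutes with all translations by density, and is therefore a translation.

In particular, the action of $\operatorname{Gal}(\bar{\mathcal K}/\mathcal K)$ on $\bar F$ is regular on $\bar Y$. It normalizes the group of translations, which is the centralizer of $g$. As $\bar Y$ is quasi-projective, Galois descent gives $Y$ and $A$ over $\mathcal K$. A translation that commutes with the Galois action comes from $A(\mathcal K)$. This applies to $g$ and proves the last assertion too. ∎

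**Corollary 3.3.** Let $f$ be Liouville integrable for a bracket of rank $2d$, so that it has no integrals beyond those required. Then the Hamiltonian vector field of every integral is a translation invariant vector field on $Y$.

*Proof.* Here $\mathcal K$ is algebraic over the field generated by the given integrals, so $\{\mathcal K,\mathcal K\}=0$. Thus each such vector field is tangent to $Y$. It is invariant under translation by $a$, hence under $A$. ∎

So such a system is algebraically completely integrable, with commutative algebraic groups as fibers.

### 3.2 Degree growth

We write $p_n\asymp q_n$ if the ratio stays between two positive constants.

**Theorem 3.4.** If $f$ is an integrable birational map of $\mathbb P^N$, then $\deg f^n\asymp n^\kappa$ for some $\kappa\in\{0,1,2\}$. In particular, the algebraic entropy $\lim\frac1n\log\deg f^n$ is zero.

*Proof.* Since $f$ is birational, $\deg f^{n+1}\asymp\deg f^n$. So it suffices to treat $g$.

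**Reduction to heights.** Let $\mathbb C'$ be an algebraic closure of $\mathbb C(p_0,q_0,\dots,p_N,q_N)$, and put $\mathbb L=\mathbb C'(t)$. The point
$$x=(p_0+q_0t:\dots:p_N+q_Nt)\in\mathbb P^N(\mathbb L)$$
parametrizes a generic line. This line misses the base locus of every $g^n$. So $\deg g^n=\operatorname{ht}(g^n(x))$, where ht is the Weil height over $\mathbb L$.

Evaluation at $x$ embeds $F$ in $\mathbb L$ and gives a point $y\in Y(\mathbb L)$. The point $g^n(x)$ corresponds to $y+na$. All these points are generic points of $Y$ over $\mathcal K$. Hence the fixed rational expressions relating the two sets of coordinates are defined at each of them.

A morphism of quasi-projective varieties increases $1+\operatorname{ht}$ by at most a constant factor. Therefore
$$\deg g^n\asymp1+\operatorname{ht}_A(na)$$
for any locally closed projective embedding of $A_{\mathbb L}$.

After a finite extension of $\mathbb L$, the group $A$ is an extension $\pi:A\to B$ of an abelian variety by a product of copies of $\mathbb G_m$ and $\mathbb G_a$. For a symmetric ample class on $B$, the Néron–Tate height gives
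$$\operatorname{ht}_B(n\pi(a))=n^2\,\widehat{\operatorname{ht}}(\pi(a))+O(1). \tag{3.1}$$
If $A=B$, we are done. Otherwise $A$ is a fiber product over $B$ of extensions by a single group $L=\mathbb G_m$ or $\mathbb G_a$, and we may assume that there is only one.

Compactify $A$ to a $\mathbb P^1$-bundle over $B$. The boundary divisor is relatively ample. So, if $\lambda_\nu\ge0$ are its local heights at the places $\nu$ of $\mathbb L$,
$$1+\operatorname{ht}_A\asymp1+\operatorname{ht}_B\circ\pi+\sum_\nu\lambda_\nu . \tag{3.2}$$

**Local heights.** Cover $B$ by finitely many affine charts with sections $s_i$ of $\pi$. Since $B$ is projective, for every $\nu$ each point of $B(\mathbb L)$ is $\nu$-bounded in some chart. The bounds are independent of the point and trivial for almost all $\nu$ [BG, §2.6].

For $P\in A(\mathbb L)$ choose such a chart $i$ for $\pi(P)$, and put
$$\mu_\nu(P)=\nu\bigl(P-s_i(\pi(P))\bigr),$$
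where the difference is read as an element of $L$.

The cocycles $s_i(b)+s_j(b')-s_l(b+b')$ are regular $L$-valued functions, so they are $\nu$-bounded on the chosen sets. Hence there are constants $c_\nu\geq0$, almost all zero, with
$$
\begin{aligned}
|\mu_\nu(P+Q)-\mu_\nu(P)-\mu_\nu(Q)|&\le c_\nu &&(L=\mathbb G_m),\\
\mu_\nu(P+Q)&\ge\min\bigl(\mu_\nu(P),\mu_\nu(Q),-c_\nu\bigr)&&(L=\mathbb G_a).
\end{aligned}
$$
Up to errors of the same kind, $\lambda_\nu=|\mu_\nu|$ in the first case and $\lambda_\nu=\max(0,-\mu_\nu)$ in the second.

In the first case, $|\mu_\nu(na)-n\hat\mu_\nu|\le c_\nu$ for real numbers $\hat\mu_\nu$, almost all zero. Thus
$$\sum_\nu\lambda_\nu(na)=n\sum_\nu|\hat\mu_\nu|+O(1).$$
In the second case, $\sum_\nu\lambda_\nu(na)$ is bounded. With (3.1) and (3.2), we obtain $\deg g^n\asymp1+C_1n+C_2n^2$ for some $C_1,C_2\ge0$. ∎

## 4 Action-angle variables for the ultradiscrete dynamics

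### 4.1 Linearization of time evolution

In this section $f$ is integrable and subtraction-free, and $T$ is reversible. Two states lie in the same *level set* if $I^{\rm trop}$ takes the same value on them for every $I\in\mathcal K^*$. Thus a level set is specified by a valuation $v=v_w|_{\mathcal K}$, which serves as the action variable. By Proposition 2.3, $T^s$ preserves each level set.

**Theorem 4.1.**

(i) There are finitely many integrals $I_1,\dots,I_m$ such that the level sets are exactly the nonempty fibers of $(I_1^{\rm trop},\dots,I_m^{\rm trop})$.

(ii) For every level set $\mathcal L$ there exist

- an integer $r\le d$ and a discrete subgroup $\Lambda\subset\mathbb R^r$,
- a finite group $\mathfrak W$ of affine automorphisms of $\mathcal J=\mathbb R^r/\Lambda$, with linear parts in $GL_r(\mathbb Z)$ and order bounded in terms of $f$ alone,
- an element $\mathbf h\in\mathcal J$ whose translation commutes with $\mathfrak W$, and
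- a piecewise affine map $\Psi:\mathcal J\to\mathcal L$ with integer slopes,

such that $\Psi$ induces a homeomorphism $\mathcal J/\mathfrak W\to\mathcal L$ and
$$T^s(\Psi(\xi))=\Psi(\xi+\mathbf h). \tag{4.1}$$
If $A$ is an abelian variety, then $\mathcal J$ is compact.

(iii) If $\mathcal L$ contains an integer state, the origin of $\mathcal J$ can be chosen so that $\Lambda\subset\mathbb Z^r$, $\mathbf h\in\mathbb Z^r/\Lambda$ and $\Psi^{-1}(\mathbb Z^N)=\mathbb Z^r/\Lambda$. Hence
$$\mathcal L\cap\mathbb Z^N\simeq(\mathbb Z^r/\Lambda)/\mathfrak W .$$

(iv) If $\mathcal L$ contains a state with $\mathbb Q$-independent coordinates, then $r=d$. Suppose in addition that $f$ is Liouville integrable for a log-canonical bracket $\{x^m,x^n\}=b(m,n)x^{m+n}$ of rank $2d$. Then $\mathfrak W$ can be taken trivial, so $\mathcal L$ is the product of a torus and a vector space.

Part (i) is proved in Appendix C, and the other parts in Sections 4.2–4.5.

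### 4.2 Level sets as minima of the weight

Let $\eta$ be a nonzero translation invariant top form on $Y$.

**Lemma 4.2.** The group $A$ is semiabelian. Let $\mathcal L$ be the level set of $v$. Then $w\mapsto v_w$ identifies $\mathcal L$ with the set of those extensions $u$ of $v$ to $F$, Abhyankar over $\mathcal K$, that minimize $\operatorname{wt}_u(\eta)$.

*Proof.* Write $\omega=\varphi\,\beta\wedge\eta$, with $\beta$ a top form of $\mathcal K$ and $\varphi\in F^*$. Proposition 2.3 gives $g^*\varphi=\pm\varphi$, so $\varphi\in\mathcal K$. We may therefore assume that
$$\omega=\beta\wedge\eta .$$

If $A$ were not semiabelian, it would contain a subgroup $\mathbb G_a$ defined over $\mathcal K$. Then $F=F'(t)$, where $F'$ is the field of invariants and $\mathbb G_a$ acts by shifting $t$. Invariance of $\omega$ gives $\omega=\omega'\wedge\mathrm dt$, with $\omega'$ a top form of $F'$. The valuation at $t=\infty$ would give $\omega$ the weight $-1$, contradicting (2.2).

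By (2.1) and (2.2), every $u$ as in the statement satisfies $\operatorname{wt}_u(\eta)\ge-\operatorname{wt}_v(\beta)$. Equality holds exactly when $u$ is monomial, and it is attained because $\mathcal L$ is nonempty. ∎

### 4.3 Construction of the angle variables

Fix an extension of $v$ to $\bar{\mathcal K}$. Let $\mathbb K$ be the completion of $\bar{\mathcal K}$, and let $\mathcal G\subset\operatorname{Gal}(\bar{\mathcal K}/\mathcal K)$ be the decomposition group. A point $y_0\in Y(\bar{\mathcal K})$, chosen independently of $v$, identifies $Y_{\mathbb K}$ with $A_{\mathbb K}$.

We use Raynaud's uniformization in the following form [BL], [Ber, §6.5], [BX, §1].

- There are an extension $1\to\mathbb G_m^r\to E\to B\to0$, where $B$ is an abelian variety with good reduction, and an analytic covering homomorphism $E^{\rm an}\to A_{\mathbb K}^{\rm an}$.
- The smooth formal model of $B$ is covered by affine opens $\mathfrak U$ over which $E$ is a product. The fiber coordinates $t_1,\dots,t_r$ are determined up to units on $\mathfrak U$.
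- The map $\operatorname{trop}(u)=(u(t_j))_j$ is compatible with the group law. It sends the kernel of the covering isomorphically onto a discrete subgroup $\Lambda\subset\mathbb R^r$, which is a lattice if $A$ is abelian.
- These data are functorial. They are defined over a finite extension of the completion of $\mathcal K$.

The semiabelian case follows from the abelian one by pulling $A$ back to the uniformization of its abelian quotient. If $v$ is trivial, one simply takes $E=A_{\mathbb K}$ and $\Lambda=0$.

Let $u_B\in B^{\rm an}$ be the unique point reducing to the generic point of the special fiber. For $\xi\in\mathbb R^r$ define $u_\xi\in E^{\rm an}$ by
$$u_\xi\Bigl(\sum_n\varphi_nt^n\Bigr)=\min_n\bigl(u_B(\varphi_n)+\langle n,\xi\rangle\bigr). \tag{4.2}$$
This is a continuous section of trop. It descends to an embedding of $\mathcal J=\mathbb R^r/\Lambda$ into $A^{\rm an}_{\mathbb K}$, whose image is Berkovich's skeleton. The points $u_\xi$ are Abhyankar over $\mathbb K$.

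**Lemma 4.3.** Among the Abhyankar valuations of $\mathbb K(Y)/\mathbb K$, the weight of $\eta$ is minimal exactly at the $u_\xi$.

*Proof.* Lift such a valuation $u$ to $E^{\rm an}$. This does not change its completed residue field. Choose $\mathfrak U$ containing the reduction of the image of $u$ in $B^{\rm an}$, with étale coordinates $z_1,\dots,z_{d-r}$. Then $u(z_j)\ge0$.

After rescaling $\eta$ by a constant independent of $u$, we have
$$\eta=\epsilon\;\mathrm dz_1\wedge\dots\wedge\mathrm dz_{d-r}\wedge\mathrm d\log t,$$
with $\epsilon$ a unit on $\mathfrak U$. The derivations $D_i$ of Lemma 2.2 are continuous, so $\eta$ can be evaluated on them in these analytic coordinates.

It follows that $\operatorname{wt}_u(\eta)\ge0$. Equality holds if and only if all $u(z_j)=0$ and $(z,t)$ is independent over $\mathbb K$. This means two things. First, the residues of the $z_j$ are algebraically independent, so $u$ lies over $u_B$. Second, $t$ is independent over the completed residue field of $u_B$. Together they say that $u$ has the form (4.2). ∎

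*Proof of Theorem 4.1 (ii).* An extension $u$ of $v$ to $F$ extends to $\bar F$ compatibly with the chosen valuation of $\bar{\mathcal K}$, and these extensions form one $\mathcal G$-orbit. Algebraic extension and completion of the ground field preserve independence. So they preserve both the Abhyankar property and the weight.

By Lemmas 4.2 and 4.3, the map
$$\Psi(\xi)=\bigl(u_\xi(x_1),\dots,u_\xi(x_N)\bigr)$$
satisfies $u_\xi|_F=v_{\Psi(\xi)}$ and induces a bijection $\mathcal J/\mathcal G\to\mathcal L$.

This bijection is a homeomorphism. Indeed, $w\mapsto v_w$ embeds $\mathcal L$ in the analytification of $Y$ over the completion of $\mathcal K$, and that space is the topological quotient $Y^{\rm an}_{\mathbb K}/\mathcal G$ [Ber, Corollary 1.3.6].

Near a point $u_\xi$, each $x_i$ has the same valuation as some rational function on $E$, because such functions are dense in the completed residue field. By (4.2), $\Psi$ is thus piecewise affine with integer slopes.

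An element of $\mathcal G$ acts on $Y_{\mathbb K}=A_{\mathbb K}$ as a semilinear group automorphism followed by a translation. So it acts on $\mathcal J$ by an affine map, whose linear part is its action on the cocharacters of $\mathbb G_m^r$. Let $\mathfrak W$ be the group of these affine maps.

The stabilizer of $y_0$ has index at most $[\mathcal K(y_0):\mathcal K]$ in $\mathcal G$, and it acts linearly through a finite subgroup of $GL_r(\mathbb Z)$. By Minkowski's bound on such subgroups, $|\mathfrak W|$ is bounded independently of $v$.

Finally, translation by $a$ preserves $\eta$, so it permutes the $u_\xi$. It adds $\mathbf h=\operatorname{trop}(a)$ to $\xi$. It commutes with $\mathcal G$ because $a\in A(\mathcal K)$. By Proposition 2.3 it induces $T^s$ on $\mathcal L$, which is (4.1). ∎

### 4.4 Integer states

*Proof of Theorem 4.1 (iii).* A state $w$ is integral if and only if $v_w$ is $\mathbb Z$-valued. So $v$ is $\mathbb Z$-valued here.

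In residue characteristic zero, the inertia group of a Galois extension is the character group of the quotient of the value groups. It acts on the graded ring by multiplying each graded piece by the value of the character. Hence there is a unique $\sigma\in\mathcal G$ acting on the degree $\lambda$ part of $\operatorname{gr}\bar{\mathcal K}$ by $e^{2\pi i\lambda}$.

Apply the same description to $\bar F/F$, which has the same Galois group. We obtain the following criterion.

$(\ast)$ The state $\Psi(\xi)$ is integral if and only if $\sigma$ fixes $u_\xi$ and acts on each degree $\lambda$ part of its graded ring by $e^{2\pi i\lambda}$.

If $v$ is trivial, then $\sigma=1$ and the value group of $u_\xi$ is generated by the $\xi_j$. So $(\ast)$ reads $\xi\in\mathbb Z^r$.

Suppose $v$ is nontrivial. The value group of $\mathbb K$ is then $\mathbb Q$, and an integer state $\Psi(\xi_0)$ has $\xi_0\in\mathbb Q^r$. Moving the origin to a suitable point of $Y(\mathbb K)$, we may assume $\xi_0=0$. Lift the action of $\sigma$ to $E^{\rm an}$ so that it fixes $u_0$.

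This lift preserves $\operatorname{trop}^{-1}(0)$, which is the generic fiber of a smooth formal group. The special fiber of that group is semiabelian, and its function field is the residue field of $u_0$. By $(\ast)$, $\sigma$ acts trivially on this field, and hence on the special fiber.

Consequently $\sigma$ acts trivially on the characters of $\mathbb G_m^r$ and on the reduction of $B$. Moreover it multiplies each $t_j$ by a unit congruent to $1$. It therefore fixes every $u_\xi$.

Up to homogeneous fractions, the graded ring of $u_\xi$ is generated by $\operatorname{gr}\mathbb K$, the residue field of $u_B$, and the initial forms of the $t_j$. On the first two, $\sigma$ acts as $(\ast)$ requires. It fixes the initial form of $t_j$, which has degree $\xi_j$. Thus $(\ast)$ holds if and only if $\xi\in\mathbb Z^r$.

In both cases, $\Psi$ is $\Lambda$-periodic and $T$ preserves integer states. This gives $\Lambda\subset\mathbb Z^r$ and $\mathbf h\in\mathbb Z^r/\Lambda$. ∎

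### 4.5 Generic states

*Proof of Theorem 4.1 (iv).* Let $w=\Psi(\xi)$ have $\mathbb Q$-independent coordinates. The value group of $u_\xi$ has rational rank $N$. By (4.2) this rank is at most $r$ plus the rational rank of $v$, and the latter is at most $k$. Hence $r=d$ and $v$ has rational rank $k$. Thus $E=\mathbb G_m^d$. The residue field of $v_w$ is $\mathbb C$, and therefore so is that of $\mathbb K$.

Now assume that the bracket is log-canonical of rank $2d$. For $I\in\mathcal K^*$, put $V_I=I^{-1}\{I,\cdot\}$. By Corollary 3.3,
$$V_I=\sum_jc_j(I)\,t_j\frac{\partial}{\partial t_j},\qquad c_j(I)\in\mathbb K .$$
The derivation $V_I$ is bounded at $v_w$ because the bracket is log-canonical. By Lemma 2.2 it is bounded at $u_\xi$. So the $c_j(I)$ have nonnegative valuation and reduce to a vector $\bar c(I)\in\mathbb C^d$.

The field $V_I$ is defined over $\mathcal K$, and $\mathcal G$ acts trivially on $\mathbb C$. Hence $\bar c(I)$ is fixed by the linear part of every element of $\mathfrak W$.

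Let $x^{m_I}$ be the leading monomial of $I$ at $w$. The derivation induced by $V_I$ on $\operatorname{gr}F$ is
$$x^n\mapsto b(m_I,n)\,x^n ,$$
and it depends linearly on $\bar c(I)$. The $m_I$ form a group of rank $k=N-d$, while the kernel of $b$ has dimension $N-2d$. So these derivations span a space of dimension at least $d$, and the $\bar c(I)$ span $\mathbb C^d$.

It follows that $\mathfrak W$ consists of translations. They can be absorbed into $\Lambda$. ∎

### 4.6 Dynamical period and tropical theta functions

**Corollary 4.4.** Let $\mathcal L$ be a compact level set containing an integer state. Then $\mathbb Z^r/\Lambda$ is finite, and the number of integer states in $\mathcal L$ is
$$\frac1{|\mathfrak W|}\sum_{\gamma\in\mathfrak W}\bigl|(\mathbb Z^r/\Lambda)^\gamma\bigr| .$$
The period of $\Psi(\xi)$ under $T^s$ is the least $n\ge1$ with $\xi+n\mathbf h\in\mathfrak W\xi$. It divides the order of $\mathbf h$, and the quotient is at most $|\mathfrak W|$.

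*Proof.* The count is Burnside's lemma applied to Theorem 4.1 (iii). The description of the period is (4.1). If $n$ is the period, all points $\xi+jn\mathbf h$ lie in $\mathfrak W\xi$, which gives the last bound. ∎

The shortening of the period by $\mathfrak W$ is the general counterpart of the correction by the order of symmetry in [KT].

**Remark 4.5.** Suppose $A$ is an abelian variety. Each $x_i$ is then a ratio of two theta functions, and the valuation of a theta function along the skeleton is a tropical theta function [FRSS]. So each coordinate of $T^{sn}(\Psi(\xi))$ has the form
$$\Theta_i(\xi+n\mathbf h)-\Theta'_i(\xi+n\mathbf h),$$
where $\Theta_i$ and $\Theta_i'$ are tropical theta functions, in general of higher level.

**Remark 4.6.** The same $\Psi$ linearizes a whole commuting family. By Theorem 3.2, a birational map that fixes $\mathcal K$ and commutes with $f$ is a translation by some $a_1\in A(\mathcal K)$. If it is subtraction-free, its ultradiscretization acts on $\mathcal J$ by adding $\operatorname{trop}(a_1)$.

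## A Proof of Lemma 2.2

(i) A bounded derivation $D$ is continuous, so it extends to a bounded derivation of the completion. It remains to treat a finite extension of a complete field.

In residue characteristic zero such an extension is tame. It is a tower of simple extensions, each generated by an element $\gamma$ of one of two kinds:

- a unit whose minimal polynomial $Q$ has irreducible reduction;
- a root of $\gamma^n=c$, where $u(\gamma)$ has order $n$ modulo the previous value group.

In both cases $u(\sum a_j\gamma^j)=\min_j u(a_j\gamma^j)$, where $j$ runs over the exponents smaller than the degree. Differentiating $Q(\gamma)=0$ or $\gamma^n=c$ gives $u(D\gamma)\ge u(\gamma)$, because $Q'(\gamma)$ and $n$ are units. Hence the extension of $D$ is bounded.

The $D_i$ are bounded on $K(y)$ because $y$ is independent, and $F$ is finite over $K(y)$.

(ii) The inequality follows from (i). Each $D_i$ induces a derivation $\bar D_i$ of $\operatorname{gr}F$ over $\operatorname{gr}K$.

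If the determinant has valuation zero, the matrix $(\bar D_i\bar z_j)$ is nonsingular, where $\bar z_j$ is the initial form of $z_j$. By the Jacobian criterion in characteristic zero, the $\bar z_j$ are algebraically independent.

Conversely, let $z$ be independent. The residue of $D_iz_j/z_j$ depends only on $\bar z_j$, so we may assume $z_j\in F$. Exchanging the roles of $y$ and $z$ shows that the inverse of the determinant also has nonnegative valuation. ∎

## B Proof of Lemma 3.1

Let $\theta$ be closed and regular on a smooth affine variety $U$. The quasi-Albanese map $U\to S$, with $S$ semiabelian, induces an isomorphism on $H^1(\,\cdot\,,\mathbb C)$.

Let $\tilde S\to S$ be the pullback of the universal vector extension of the abelian quotient of $S$. Every class in $H^1(\tilde S,\mathbb C)=H^1(S,\mathbb C)$ is represented by an invariant one-form on $\tilde S$.

Torsors under vector groups are trivial over the affine variety $U$. So the quasi-Albanese map lifts to $\alpha:U\to\tilde S$. Choose an invariant form $\eta_0$ with $\alpha^*\eta_0$ cohomologous to $\theta$. By Grothendieck's comparison theorem, $\theta=\alpha^*\eta_0+\mathrm d\varphi$ for a regular function $\varphi$. The required map is $(\alpha,\varphi):U\to\tilde S\times\mathbb G_a$. ∎

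## C Proof of Theorem 4.1 (i)

By the toroidalization theorem [AK, Theorem 2.1], the extension $F/\mathcal K$ has a model
$$(X,D_X)\to(S,D_S)$$
that is a toroidal morphism of smooth projective varieties with simple normal crossing divisors. We may arrange that $X$ dominates $(\mathbb P^1)^N$ and that $D_X$ contains the preimage of the toric boundary. Then $\omega$ is a global section of $\Omega^N_X(\log D_X)$.

Fix a state $w$ and put $v=v_w|_{\mathcal K}$. At the center of $v$, the sheaf $\Omega^k_S(\log D_S)$ has a generator $\mathrm d\log z$. Here $z$ consists of local equations of the components of $D_S$ through the center, together with units.

A toroidal morphism is log smooth in characteristic zero. So this generator can be completed to a generator $\mathrm d\log z\wedge\mathrm d\log z'$ of $\Omega^N_X(\log D_X)$ at the center of $v_w$. The form $\omega$ is a regular multiple of it and has weight zero. By Lemma 2.2, $(z,z')$ is independent at $v_w$, so $z$ is independent at $v$.

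The residues of the units among the $z_j$ are thus algebraically independent. Hence the center of $v$ is the generic point of a stratum of $(S,D_S)$, and $v$ is monomial in the local equations of $D_S$ there. Such a valuation is determined by the finitely many numbers $v(\mathcal I_Z)$, where $\mathcal I_Z$ runs over the ideal sheaves of the proper closed strata. Indeed, these numbers determine both the center and the values on the local equations.

Choose a very ample $\mathcal O(1)$ for which every $\mathcal I_Z(1)$ is globally generated, and a nonzero section $s_0$. Then
$$v(\mathcal I_Z)=\min_jv(s_j/s_0)-\min_lv(s'_l/s_0),$$
where the $s_j$ form a basis of sections of $\mathcal I_Z(1)$ and the $s'_l$ a basis of sections of $\mathcal O(1)$. The finitely many ratios that occur here are the required integrals. ∎
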